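\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[A Nekhoroshev theorem for NLS on $\T^d$]{A Nekhoroshev theorem with exponential times for some nonlinear Schr\"odinger equations on $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stability of the zero solution of nonlinear Schr\"odinger equations on the $d$-dimensional torus with a convolution potential. The stability times known for all the data of size $\eps$ in a fixed space are quasi-polynomial in $1/\eps$. We prove that, for a dense set of potentials, the exponential times of finite dimensional Nekhoroshev theory hold: for every small analytic or Gevrey datum, each Sobolev norm and each action is almost conserved during a time $\exp(\eps^{-a})$. The dimension and the analytic nonlinearity are arbitrary. The potentials are sums of multipliers which are constant on blocks, written in disjoint windows of the binary expansion. The same construction gives the lifespan $\exp\exp(c\sqrt{|\log\eps|})$ in $H^s(\T^d)$ for any $s>d/2$, and a Nekhoroshev theorem in the energy space for a dense set of multiplicative potentials on an interval.
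\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Nekhoroshev's theorem \cite{Nek77} is the basic stability result for nearly integrable Hamiltonian systems. Near an elliptic equilibrium with Diophantine frequencies, it says that \emph{every} solution of size $\eps$ keeps its actions almost constant during a time $\exp(\eps^{-a})$. The exponent $a$ goes to zero when the number of degrees of freedom increases, and it is an old question whether such a statement can hold for a Hamiltonian PDE. Normal form methods have so far given quasi-polynomial times, and the analysis of Bourgain \cite[(2.14)]{Bou04} points to
\begin{equation}\label{eq:B}
\exp\Big(c\,\frac{|\log\eps|^2}{\log|\log\eps|}\Big)
\end{equation}
as their natural limit, even for analytic solutions. We show here that exponential times do hold when the linear frequencies are taken in a suitable dense set.

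We consider the Cauchy problem
\begin{equation}\label{NLS}\tag{NLS}
i\partial_t u=-\Delta u+V*u+f(|u|^2)u,\qquad u(0)=u^{(0)},
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, $d\ge1$. The function $f$ is real valued, analytic near $0$, and $f(0)=0$. We write $u=\sum_k u_ke^{ik\cdot x}$ and $(V*u)_k=V_ku_k$, where $V\in\ell^\infty(\Z^d;\R)$. With $\langle k\rangle=(1+|k|^2)^{1/2}$, we set
$$
\|u\|_{H^s}^2=\sum_k\langle k\rangle^{2s}|u_k|^2,\qquad
\|u\|_{\beta,\sigma}=\sum_k e^{\beta|k|^\sigma}|u_k|,\qquad
\tau_k=\langle k\rangle^d\log^2(3+|k|).
$$
The second norm defines a Gevrey class if $0<\sigma<1$ and an analytic class if $\sigma=1$. We denote by $h^m$ the space of the real sequences $V$ with $\sum\langle k\rangle^{2m}V_k^2<\infty$. The main theorem is the following.

\begin{theorem}\label{th:main}
There is a set $\mathcal V\subset\ell^\infty(\Z^d;\R)$, such that $\mathcal V\cap h^m$ is dense in $h^m$ for every $m\ge0$, with the following property. Let $V\in\mathcal V$, $\beta>0$, $\sigma\in(0,1]$, and let $s>d$ be an integer. There exist $a,c,\eps_0>0$ such that, whenever $\eps:=\|u^{(0)}\|_{\beta,\sigma}\le\eps_0$, the problem \eqref{NLS} has a unique solution
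$$
u\in C^0([-T_\eps,T_\eps];H^s(\T^d))\quad\text{with}\quad T_\eps=\exp(\eps^{-a}).
$$
It satisfies
\begin{equation}\label{eq:norm}
\big|\,\|u(t)\|_{H^s}^2-\|u^{(0)}\|_{H^s}^2\big|\le\eps^3\quad\text{for }|t|\le T_\eps,
\end{equation}
and, for every $k\in\Z^d$,
\begin{equation}\label{eq:act}
\big|\,|u_k(t)|^2-|u^{(0)}_k|^2\big|\le\eps^3\quad\text{for }|t|\le\exp(\eps^{-c/\tau_k}).
\end{equation}
\end{theorem}

\begin{remark}
No initial datum is excluded, and the set $\mathcal V$ does not depend on $f,\beta,\sigma,s$. Let $\delta>0$. Apply \eqref{eq:act} to the modes $|k|\le n$, and \eqref{eq:norm} with $s+1$ in place of $s$ to the others. For $n$ large, this provides $a_\delta>0$ such that, for $\eps$ small enough,
$$
\sum_k\langle k\rangle^{2s}\big|\,|u_k(t)|^2-|u_k^{(0)}|^2\big|\le\delta\eps^2\quad\text{for }|t|\le\exp(\eps^{-a_\delta}).
$$
Thus the solution stays $\sqrt\delta\,\eps$-close in $H^s$ to the infinite dimensional torus determined by its initial actions.
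\end{remark}

The method also goes far beyond \eqref{eq:B} in finite regularity.

\begin{theorem}\label{th:sob}
There is a set $\mathcal V'\subset\mathcal V$, dense in $\ell^\infty(\Z^d;\R)$, with the following property. Let $V\in\mathcal V'$ and $s>s_0>d/2$. There exist $c,G,\eps_0>0$ such that, whenever $\eps:=\|u^{(0)}\|_{H^s}\le\eps_0$, the problem \eqref{NLS} has a unique solution, continuous with values in $H^s(\T^d)$, for
$$
|t|\le\exp\big(\exp(c\sqrt{|\log\eps|}\,)\big),
$$
and $\|u(t)\|_{H^{s_0}}\le G\eps$ for these times.
\end{theorem}

Finally, neither the nonlocal character of the potential nor the smoothness of the data is essential in \eqref{eq:act}. For a real $W\in L^2(0,\pi)$, let $(e_j)_{j\ge1}$ be the real orthonormal Dirichlet eigenfunctions of $-\partial_x^2+W$, ordered by increasing eigenvalues, and write $u=\sum u_je_j$.

\begin{theorem}\label{th:mult}
For a dense set of $W\in L^2((0,\pi);\R)$ there exist $c,\eps_0>0$ such that, whenever $u^{(0)}\in H^1_0(0,\pi)$ and $\eps:=\|u^{(0)}\|_{H^1}\le\eps_0$, the solution $u\in C^0(\R;H^1_0)$ of
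$$
i\partial_tu=-\partial_x^2u+W(x)u+f(|u|^2)u,\qquad u(0)=u^{(0)},
$$
satisfies, for every $j\ge1$,
$$
\big|\,|u_j(t)|^2-|u_j^{(0)}|^2\big|\le\eps^3\quad\text{for }|t|\le\exp\big(\eps^{-c/(j\log^2(3+j))}\big).
$$
\end{theorem}

\subsection{Context and comments on the literature}
Let us first compare with the results which apply to all the small data of a fixed space. Bambusi--Gr\'ebert \cite{BG06} obtained arbitrary polynomial times for typical potentials in high Sobolev regularity. For analytic data on $\T^d$, Faou--Gr\'ebert \cite{FG13} reached $\exp(|\log\eps|^{1+b})$ for any $b<1$, and Biasco--Massetti--Procesi \cite{BMP20} proved estimates of the same type in Gevrey classes on the circle. The scale \eqref{eq:B} goes back to the work of Benettin--Fr\"ohlich--Giorgilli \cite{BFG88} on lattices. Bernier--Gr\'ebert \cite{BG25} obtained it for \eqref{NLS} in $H^s$, $s>d/2$, with random multipliers which are constant on dyadic blocks. Recently Yu--Li \cite{YL26} obtained it in Gevrey classes on the circle for almost every even potential. They also built nonlocal equations showing that it is optimal under their small divisor hypothesis. The same scale appears in \cite{BCGW24}, for most of the small data of the Schr\"odinger--Poisson equation. In the energy space, the low actions are known to be almost conserved for polynomial times \cite{BG21}, in particular for the equation of Theorem \ref{th:mult} with typical $W$. In all these works the logarithm of the stability time is at most a power of $|\log\eps|$.

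Exponential times were known for special data. Bambusi \cite{Bam99} and P\"oschel \cite{Pos99} proved them for one dimensional Schr\"odinger equations near finite dimensional tori, and Bambusi--G\'erard \cite{BGe24} for perturbations of the Benjamin--Ono equation near finite gap tori. They also appear in \cite{BMP20,FM26}, with a Sobolev index which depends on $\eps$ and data which are exponentially small in $L^2$. To our knowledge, Theorems \ref{th:main} and \ref{th:mult} are the first Nekhoroshev estimates with times $\exp(\eps^{-a})$ that cover a whole ball of a fixed function space for a non integrable PDE of this kind. When the equation is energy supercritical, the existence of the solutions over such times is itself new.

In the opposite direction, small solutions of the cubic equation on $\T^2$ may become large in $H^s$, both for $V=0$ \cite{CKSTT} and for smooth $V$ \cite{Gua14}. For $V=0$, Chen \cite{Che26} has recently constructed solutions whose $H^s$ norm goes to infinity.

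Three limitations should be kept in mind. First, our potentials are dense but special. We claim nothing about potentials with independent random coefficients, for which \eqref{eq:B} may well be optimal. Second, we control weaker norms than the norm of the datum. In particular Theorem \ref{th:sob} loses an arbitrarily small amount of regularity, while \cite{BG25} loses none on its shorter time scale. Third, the exponent in \eqref{eq:act} depends on the mode. It is of order $1/(n\log^2n)$ for the $n$-th mode, to be compared with the order $1/n$ of the classical exponent for $n$ degrees of freedom. Proposition \ref{prop:kraft} shows that our small divisor estimates cannot hold with exponents of order $n$.

\subsection{Outline of the proof}
Let $\omega_k=|k|^2+V_k$. One can remove from the Hamiltonian all the monomials whose small divisor
$$
\Omega(\bk,\bl)=\omega_{\bk_1}+\dots+\omega_{\bk_q}-\omega_{\bl_1}-\dots-\omega_{\bl_q}
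$$
is at least $\nu$ in modulus, up to a remainder of size $e^{-r}$, as soon as $r^2\eps^2\ll\nu$. To take for $r$ a negative power of $\eps$, we need lower bounds on $|\Omega|$ which are polynomial in the order $q$. By the pigeonhole principle, such bounds cannot hold with a fixed exponent for all the non trivial monomials.

Our starting point is the idea of Bernier--Gr\'ebert \cite{BG25}. To control some given super-actions, only the monomials which do not commute with them have to be removed. If $V$ is constant on the corresponding blocks, these monomials have very few distinct divisors. The extreme case is $V=X\one_{|k|\le N}$. The divisors of the monomials that change the mass $\sum_{|k|\le N}|u_k|^2$ are then of the form $m_0+m_1X$ with $0<|m_1|\le q$. They involve a single number $X$, however many modes there are.

We need infinitely many observables $\sum g_k|u_k|^2$, where $g$ takes integer values, and $V$ must not depend on $\eps$. The new point is to write each $g$ in a window of the binary expansion of $V$, between two strings of $b$ zeros:
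$$
V_k=0.\,\underbrace{*\cdots*}_{p}\ \underbrace{0\cdots0}_{b}\ [\,g_k\,]\ \underbrace{0\cdots0}_{b+1}\ *\cdots
$$
The digits on the left contribute an element of $2^{-p}\Z$ to every divisor. For $q\le2^b$, the digits on the right are negligible. So the divisor of a monomial which does not commute with the observable is bounded from below, whatever the other digits are. We give each observable a sequence of windows with $b=1,2,4,\dots$, at positions $p=O(b)$. The resulting bounds are polynomial in $q$ and do not depend on the other modes involved.

It remains to control the high modes. One observable is the mass carried by $|k|>N$, with $N$ a negative power of $\eps$. It is exponentially small at $t=0$, so it remains so for an exponentially long time. On the other hand, the resonant terms only allow a polynomial growth of the high Sobolev norms. Interpolation then makes the high modes negligible in $H^s$.

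Several ingredients are classical. That averaging along a periodic linear flow is insensitive to the dimension is known from \cite{BGG89,BGi93}, and Lochak \cite{Loc92} based a proof of Nekhoroshev's theorem on periodic approximations. Frequency vectors with abnormally good rational approximations at every scale go back to Khintchine \cite{Khi26}. Non resonance conditions attached to one mode and uniform in the others were introduced in \cite{BG21}, for a fixed order. The polynomial growth argument is that of \cite{Bou96}, and the multilinear estimate behind it is adapted from \cite{BG25}.

\medskip
\noindent\textbf{Notation.} We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on the equation and on the regularity parameters. It never depends on $\eps$, $r$, $\nu$, $q$ or on the number of modes. We set $\|u\|_{\ell^1_\eta}=\sum\langle k\rangle^\eta|u_k|$ and $\|u\|_{L^2}^2=\sum|u_k|^2$.

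\section{Hamiltonian setting and normal form}\label{sec:NF}

This section is standard, apart from the use made of the normal form in \S\ref{sec:obs}. The iteration is the usual one in Nekhoroshev theory (see \cite{Pos93}), and the class of Hamiltonians slightly extends that of \cite{BG25}. We give the proofs because the dependence on $r$ and $\nu$ matters.

\subsection{Phase space}
We work with finitely many modes and recover the PDE at the end by compactness. Let $\Lambda$ be a finite set and $\omega\in\R^\Lambda$. No constant in this section depends on $\Lambda$ or $\omega$. A real function $H$ on an open subset of $\mathbb C^\Lambda$ generates the equation $i\partial_tu=\bar\partial H(u)$, where $\bar\partial H=(\partial_{\overline{u_k}}H)_{k\in\Lambda}$. Along its flow $\Phi_H^t$, the derivative of a function $Q$ is
$$
\ad_HQ=\{H,Q\}=i\sum_k\big(\partial_{u_k}H\,\partial_{\overline{u_k}}Q-\partial_{\overline{u_k}}H\,\partial_{u_k}Q\big).
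$$
For $g\in\R^\Lambda$ and $\bk,\bl\in\Lambda^q$ we set
$$
J_g(u)=\sum_kg_k|u_k|^2,\qquad g(\bk,\bl)=\sum_{j=1}^q(g_{\bk_j}-g_{\bl_j}),\qquad u_{\bk}=u_{\bk_1}\cdots u_{\bk_q}.
$$
Then
\begin{equation}\label{eq:diag}
\{J_g,u_{\bk}\overline{u_{\bl}}\}=-i\,g(\bk,\bl)\,u_{\bk}\overline{u_{\bl}}.
\end{equation}
We write $Z_2=J_\omega$, $\Omega(\bk,\bl)=\omega(\bk,\bl)$ and $\mathcal B(\rho)=\{u:\|u\|_{\ell^1}^2<\rho\}$.

\subsection{A class of analytic Hamiltonians}
\begin{definition}
Let $\mathscr H$ be the space of the formal series $Q=\sum_{q\ge2}Q^{(q)}$, where
$$
Q^{(q)}(u)=\sum_{\bk,\bl\in\Lambda^q}Q_{\bk,\bl}\,u_{\bk}\overline{u_{\bl}},
$$
the coefficients being symmetric in $\bk$, symmetric in $\bl$, and such that $Q_{\bl,\bk}=\overline{Q_{\bk,\bl}}$. We set
$$
\|Q^{(q)}\|=\max_{\bk_2,\dots,\bk_q,\bl}\ \sum_{\bk_1}|Q_{\bk,\bl}|,\qquad
\|Q\|_\rho=\sum_{q\ge2}\|Q^{(q)}\|\rho^q.
$$
We call $Q$ \emph{$\nu$-resonant} if $Q_{\bk,\bl}=0$ whenever $|\Omega(\bk,\bl)|\ge\nu$. When $\Lambda\subset\Z^d$, we say that $Q$ has \emph{zero momentum} if $Q_{\bk,\bl}=0$ whenever $\sum\bk_j\neq\sum\bl_j$.
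\end{definition}

By symmetry and reality, any of the $2q$ indices can play the role of $\bk_1$ in the definition of the norm. If $\|Q\|_\rho<\infty$, then $Q$ is a real analytic function on $\mathcal B(\rho)$, bounded by $\|Q\|_\rho$. By \eqref{eq:diag}, every element of $\mathscr H$ commutes with the mass $\|u\|_{L^2}^2$.

\begin{lemma}\label{lem:Lie}
The space $\mathscr H$ and the zero momentum condition are stable under Poisson brackets. If $\delta>0$ and $\rho'=\rho e^{-\delta}$, then for $\chi,Q\in\mathscr H$ and $n\ge1$,
$$
\frac1{n!}\|\ad_\chi^nQ\|_{\rho'}\le\Big(\frac{3\|\chi\|_\rho}{\rho'\delta^2}\Big)^n\|Q\|_\rho.
$$
\end{lemma}
\begin{proof}
The bracket $\{\chi^{(q)},Q^{(q')}\}$ is real and has degree $2(q+q'-1)$. Before symmetrization, its coefficients are the sum of two terms of the form
$$
\pm iqq'\sum_j\chi_{\dots j\dots}\,Q_{\dots j\dots}.
$$
Fix all the free indices but one. Sum the moduli first over this index, then over $j$. Each term gives at most $qq'\|\chi^{(q)}\|\|Q^{(q')}\|$. Symmetrization is an average, so
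$$
\|\{\chi^{(q)},Q^{(q')}\}\|\le2qq'\|\chi^{(q)}\|\|Q^{(q')}\|.
$$
The assertion on the momentum is clear from the same formula. Since $qe^{-q\delta}\le(e\delta)^{-1}$, we deduce
$$
\|\{\chi,Q\}\|_\varrho\le\frac{2}{e^2\varrho\,\delta_1\delta_2}\|\chi\|_{\varrho e^{\delta_1}}\|Q\|_{\varrho e^{\delta_2}}.
$$
We apply this $n$ times, with $\delta_1=\delta/2$, $\delta_2=\delta/(2n)$ and $\varrho=\rho'e^{j\delta_2}$, $0\le j<n$. We conclude with $n^n\le e^nn!$ and $8/e<3$.
\end{proof}

\begin{lemma}\label{lem:vf}
Let $Q\in\mathscr H$ and $\|u\|_{\ell^1}^2\le\rho/2$. Then
\begin{equation}\label{eq:vf1}
\|\bar\partial Q(u)\|_{\ell^1}\lesssim\rho^{-2}\|Q\|_\rho\|u\|_{\ell^1}^3.
\end{equation}
If $Q$ has zero momentum, then for $s\ge0$,
\begin{equation}\label{eq:vfs}
\|\bar\partial Q(u)\|_{H^s}\lesssim\rho^{-2}\|Q\|_\rho\|u\|_{\ell^1}^2\|u\|_{H^s}.
\end{equation}
In that case \eqref{eq:vf1} also holds, with the same absolute constant, when $\|\cdot\|_{\ell^1}$ is replaced by $\|\cdot\|_{\beta,\sigma}$ in the hypothesis and in the conclusion.
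\end{lemma}
\begin{proof}
By the definition of the norm, $\|\bar\partial Q^{(q)}(u)\|_{\ell^1}\le q\|Q^{(q)}\|\|u\|_{\ell^1}^{2q-1}$. With zero momentum, $|\bar\partial Q^{(q)}(u)|$ is pointwise bounded by $q\|Q^{(q)}\|$ times a convolution of $2q-1$ sequences $(|u_{\pm k}|)_k$. As $k\mapsto|k|^\sigma$ is subadditive, the same bound follows for $\|\cdot\|_{\beta,\sigma}$. Young's inequality gives
$$
\|\bar\partial Q^{(q)}(u)\|_{H^s}\le q(2q)^{s+1}\|Q^{(q)}\|\|u\|_{\ell^1}^{2q-2}\|u\|_{H^s}.
$$
We sum over $q$, using $\|u\|^{2q-4}\le(\rho/2)^{q-2}$. The factor $2^{-q}$ absorbs the powers of $q$.
\end{proof}

\subsection{The normal form theorem}
From now on $H=Z_2+P$, where $P\in\mathscr H$ satisfies $\|P\|_{\rho_*}\le M$ for some fixed $\rho_*,M>0$.

\begin{theorem}\label{th:BNF}
There exists $c_0\in(0,1]$, depending only on $\rho_*$ and $M$, such that the following holds. Let $r\ge1$ be an integer, $\nu\in(0,1]$ and
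$$
\rho=c_0\,\nu/r^2.
$$
There is a smooth symplectic map $\Psi:\mathcal B(\rho/8)\to\mathcal B(\rho/2)$ such that
$$
H=(Z_2+L+R)\circ\Psi\quad\text{on }\mathcal B(\rho/8),
$$
where $L,R\in\mathscr H$, $L$ is a $\nu$-resonant polynomial of degree at most $2r$, and
\begin{equation}\label{eq:BNF}
\|L\|_\rho\lesssim\rho^2,\qquad\|R\|_\rho\lesssim e^{-r}\rho^2,\qquad
\|\Psi(u)-u\|_{\ell^1}\lesssim\nu^{-1}\|u\|_{\ell^1}^3.
\end{equation}
If $P$ has zero momentum, so do $L$ and $R$. In that case, for $s\ge0$,
\begin{equation}\label{eq:PsiHs}
\|\Psi(u)-u\|_{H^s}\lesssim\nu^{-1}\|u\|_{\ell^1}^2\|u\|_{H^s},
\end{equation}
and $\|\Psi(u)\|_{\beta,\sigma}\le2\|u\|_{\beta,\sigma}$ whenever $\|u\|_{\beta,\sigma}^2<\rho/8$.
\end{theorem}

\begin{proof}
\emph{Step 1: The induction.} Let $\rho_j=\rho e^{2-j/r}$ for $0\le j\le r$. We take $c_0\le e^{-2}\rho_*$, so that
$$
\|P\|_{\rho_0}\le\mathfrak m:=M(\rho_0/\rho_*)^2\lesssim\rho^2.
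$$
We construct $H_j=Z_2+L_j+R_j$, with $L_j$ $\nu$-resonant and
\begin{equation}\label{eq:ind}
\|R_j\|_{\rho_j}\le\mathfrak m e^{-j},\qquad\|L_j\|_{\rho_j}\le\mathfrak m\sum_{i<j}e^{-i}\le2\mathfrak m.
\end{equation}
We start from $L_0=0$ and $R_0=P$.

\emph{Step 2: The cohomological equation.} Split $R_j=R_j'+R_j''$, where $R_j''$ collects the monomials with $|\Omega|\ge\nu$. Let $\chi_j\in\mathscr H$ have the coefficients $i(R_j'')_{\bk,\bl}/\Omega(\bk,\bl)$ for these monomials, and no others. By \eqref{eq:diag}, $\{\chi_j,Z_2\}=-R_j''$, and $\|\chi_j\|_{\rho_j}\le\nu^{-1}\mathfrak m e^{-j}$. The series $H_{j+1}:=\sum_{n\geq 0}\ad_{\chi_j}^nH_j/n!$ has the required form, with $L_{j+1}=L_j+R_j'$ and
$$
R_{j+1}=\sum_{n\ge1}\frac{\ad_{\chi_j}^n(L_j+R_j)}{n!}-\sum_{n\ge1}\frac{\ad_{\chi_j}^nR_j''}{(n+1)!}.
$$
We apply Lemma \ref{lem:Lie} with $\delta=1/r$. The ratio appearing there is
$$
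\vartheta_j=3r^2\|\chi_j\|_{\rho_j}/\rho_{j+1}\lesssim c_0e^{-j}.
$$
We choose $c_0$ so that $\vartheta_j\le e^{-j-1}/8$. Then $\|R_{j+1}\|_{\rho_{j+1}}\le2\vartheta_j\cdot4\mathfrak m\le\mathfrak m e^{-j-1}$, which proves \eqref{eq:ind} at the next step.

\emph{Step 3: The change of variables.} Let $u\in\mathcal B(\rho/8)$. Starting from $u$, follow the flows of $-\chi_0,\dots,-\chi_{r-1}$ in this order, each during one unit of time. Call $w(t)$, $0\le t\le r$, the resulting curve and set $\Psi(u)=w(r)$. As long as $w\in\mathcal B(\rho/2)$, \eqref{eq:vf1} gives
$$
\|\partial_tw\|_{\ell^1}\lesssim\nu^{-1}e^{-j}\|w\|_{\ell^1}^3\quad\text{on }(j,j+1).
$$
Now $\sum e^{-j}\le2$ and $\nu^{-1}\|u\|_{\ell^1}^2\le c_0$. If $c_0$ is small enough, a continuity argument shows that $w$ is defined on $[0,r]$ and that $\|w(t)\|_{\ell^1}\le\frac32\|u\|_{\ell^1}$. The last estimate of \eqref{eq:BNF} follows by integration. With zero momentum, the same argument applies to $\|\cdot\|_{\beta,\sigma}$, and \eqref{eq:vfs} together with Gr\"onwall's lemma gives \eqref{eq:PsiHs}. The map $\Psi$ is symplectic, being a composition of Hamiltonian flows.

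We have $w(j)=\Phi^1_{\chi_j}(w(j+1))$. Apply Taylor's formula to $t\mapsto H_j(\Phi^t_{\chi_j}(w(j+1)))$ on $[0,1]$. By Step 2, the remainder of order $n$ goes to $0$ as $n\to\infty$. Hence $H_j(w(j))=H_{j+1}(w(j+1))$, and so $H=H_r\circ\Psi$.

\emph{Step 4: Conclusion.} Let $L$ be the part of $L_r$ of degree at most $2r$, and let $R=R_r+L_r-L$. Since $\rho_r=e\rho$, we have $\|L_r-L\|_\rho\le e^{-r}\|L_r\|_{\rho_r}$. Thus \eqref{eq:ind} implies \eqref{eq:BNF}.
\end{proof}

\subsection{Almost conserved quantities}\label{sec:obs}
The next definition makes sense for an arbitrary, possibly infinite, set of indices. The property is inherited by subsets of indices. It persists if $r$ or $\nu$ is decreased, and if a constant is added to $\omega$.

\begin{definition}\label{def:sep}
A sequence $g$ is \emph{$(r,\nu)$-separated} (by $\omega$) if, for all $1\le q\le r$ and all $q$-tuples $\bk,\bl$,
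$$
g(\bk,\bl)\ne0\quad\Longrightarrow\quad|\Omega(\bk,\bl)|\ge\nu.
$$
\end{definition}

\begin{corollary}\label{cor:cons}
In the setting of Theorem \ref{th:BNF}, let $u:[0,T]\to\mathcal B(\rho/8)$ solve $i\partial_tu=\bar\partial H(u)$, and let $v=\Psi(u)$. Then $\|v(t)\|_{L^2}$ is constant. If $g$ is $(r,\nu)$-separated, then
$$
|J_g(v(t))-J_g(v(0))|\lesssim t\,e^{-r}\|g\|_{\ell^\infty}\sup_{[0,T]}\|u\|_{\ell^1}^4.
$$
\end{corollary}
\begin{proof}
Since $\Psi$ is symplectic, $v$ follows the flow of $Z_2+L+R$, which conserves the mass. By \eqref{eq:diag}, $J_g$ commutes with $Z_2$ and with every monomial of $L$. Finally
$$
|\{R,J_g\}(v)|\le2\|g\|_{\ell^\infty}\|v\|_{\ell^1}\|\bar\partial R(v)\|_{\ell^1},
$$
and we use \eqref{eq:vf1} and \eqref{eq:BNF}.
\end{proof}

\begin{proposition}\label{prop:act}
Let $G\ge1$. There exists $\eps_0>0$, depending only on $G,\rho_*,M$, with the following property. Let $k\in\Lambda$ and $\alpha\ge1$ be such that $\one_{\{k\}}$ is $(r,(2r)^{-\alpha})$-separated for all $r\ge1$. If $\eps\le\eps_0$ and a solution satisfies $\|u(t)\|_{\ell^1}\le G\eps$ on $[0,T]$, then
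$$
\big|\,|u_k(t)|^2-|u_k(0)|^2\big|\le\eps^3\quad\text{for }0\le t\le\min\big(T,\exp(\eps^{-1/(12\alpha)})\big).
$$
\end{proposition}
\begin{proof}
Here the constants may depend on $G$, but not on $\alpha$. Let $y=\eps^{-1/(6\alpha)}$ and $r=\lfloor y/2\rfloor$. Since $\sqrt y\le(y+1)/2\le r+2$, the times under consideration satisfy $t\le e^{r+2}$. If $r=0$, it is enough to note that $|\partial_t|u_k|^2|\lesssim\eps^4$ by \eqref{eq:vf1}.

If $r\ge1$, we take $\nu=(2r)^{-\alpha}$. Then $\nu/r^2\ge y^{-3\alpha}=\eps^{1/2}$, so $u(t)\in\mathcal B(\rho/8)$ for small $\eps$. By Corollary \ref{cor:cons}, $|v_k|^2$ varies by $O(\eps^4)$. By \eqref{eq:BNF}, $|u_k|^2-|v_k|^2=O(\eps^{7/2})$.
\end{proof}

\section{Proofs of the theorems}

Until \S\ref{sec:mult}, the frequencies are $\omega_k=|k|^2+V_k$, $k\in\Z^d$.

\subsection{Construction of the potentials}
We set
$$
\mathcal D=\{2^{2^j}:j\ge0\},\qquad N_{n,i}=2^{2^{i/n}}\quad(n\ge1,\ i\ge0).
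$$

\begin{definition}\label{def:V}
A sequence $V\in\ell^\infty(\Z^d;\R)$ belongs to $\mathcal V$ if there exists $A\ge1$ such that
\begin{itemize}
\item[(a)] for all $k\in\Z^d$ and $r\ge1$, $\one_{\{k\}}$ is $(r,(2r)^{-A\tau_k})$-separated;
\item[(b)] for all integers $s\ge0$ and all $N\in\mathcal D$, $(\langle k\rangle^{2s}\one_{|k|\le N})_k$ is $(N,N^{-2^sA})$-separated.
\end{itemize}
It belongs to $\mathcal V'$ if, in addition,
\begin{itemize}
\item[(c)] for all integers $n,b\ge1$ and $0\le i\le nb$, $(\one_{|k|\le N_{n,i}})_k$ is $(2^b,2^{-2^nAb^2})$-separated.
\end{itemize}
\end{definition}

All the small divisor estimates come from the following elementary fact.

\begin{lemma}\label{lem:window}
Let $p,b,h\ge0$ be integers and $p'=p+b+h$. Assume that, for all $k$,
$$
\omega_k=2^{-p}z_k+2^{-p'}g_k+\delta_k,
$$
where $z_k,g_k\in\Z$, $0\le g_k<2^h$ and $0\le\delta_k\le2^{-p'-b-1}$. Then $g$ is $(2^b,2^{-p'-1})$-separated.
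\end{lemma}
\begin{proof}
Let $q\le2^b$ and $g(\bk,\bl)\ne0$. We have $|g(\bk,\bl)|<2^{b+h}$, so the integer $2^{b+h}z(\bk,\bl)+g(\bk,\bl)$ is not zero. Hence
$$
|\Omega(\bk,\bl)|\ge2^{-p'}-q\,2^{-p'-b-1}\ge2^{-p'-1}.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:dense}
Let $V^{(0)}$ be a bounded sequence with values in $2^{-p_0}\Z$, and let $B\ge p_0$ be a power of two, large enough in terms of $d$. There exist $V\in\mathcal V$ and $V'\in\mathcal V'$ such that, for all $k$,
$$
0\le V_k-V_k^{(0)}\le\max(2,|k|)^{-B},\qquad0\le V_k'-V_k^{(0)}\le2^{-B}.
$$
In particular, $\mathcal V\cap h^m$ is dense in $h^m$ for every $m\geq 0$, and $\mathcal V'$ is dense in $\ell^\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: The list of observables.} We draw up a list of items. Each item consists of an integer valued sequence $g$, of integers $b,h$ with $0\le g<2^h$, and of a power of two $E\ge B$, called its level. For every $j\ge0$, the list contains the following items, all with $b=2^j$:
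$$
\begin{array}{llll}
\text{(a)}&g=\one_{\{k\}},\ \ k\in\Z^d,&h=1,&E=2^j\,2^{\lceil\log_2\tau_k\rceil}B;\\[2pt]
\text{(b)}&g=\langle\cdot\rangle^{2s}\one_{|\cdot|\le2^{2^j}},\ \ s\ge0,&h=3s2^j+1,&E=2^j\,2^sB;\\[2pt]
\text{(c)}&g=\one_{|\cdot|\le N_{n,i}},\ \ n\ge1,\ 0\le i\le n2^j,\quad&h=1,&E=4^j\,2^nB.
\end{array}
$$
In (b), $g$ takes integer values because $s$ is an integer, and $g<2^h$ because $1+N^2\le N^3$ for $N\ge2$.

\emph{Step 2: Allocation of the windows.} Each item needs a window of $h+2b+1$ consecutive binary positions. This length is at most $4\cdot2^j$ in the cases (a) and (c), and at most $(3s+4)2^j$ in the case (b). Once the level $E$ is given, each value of $k$, $s$ or $n$ corresponds to at most one $j$. So the total length of the windows of level $E$ is at most
$$
\frac EB\Big(\sum_{k\in\Z^d}\frac4{\tau_k}+\sum_{s\ge0}\frac{3s+4}{2^s}+\sum_{n\ge1}\frac{8n}{2^n}\Big).
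$$
The three series converge, and this is at most $E$ if $B$ is large. We can therefore assign to the items pairwise disjoint intervals of integers
$$
(p,p'+b+1]\subset(E,2E],\qquad p'=p+b+h.
$$
We define
$$
V'=V^{(0)}+\sum_{\text{items}}2^{-p'}g,
$$
and we define $V$ by the same formula without the items (c).

\emph{Step 3: Size of the perturbation.} The nonzero binary digits of $2^{-p'}g_k$ lie in the window of the item. So any sum of such terms whose windows lie beyond the position $p$ is at most $2^{-p}$. This gives the bound on $V'$. An item (a) or (b) with $g_k\ne0$ has level at least $B\log_2\max(2,|k|)$, which gives the bound on $V$.

\emph{Step 4: The small divisors.} Fix an item occurring in the sum. The numbers $|k|^2$, $V_k^{(0)}$ and the terms of the earlier windows belong to $2^{-p}\Z$. The terms of the later windows add up to at most $2^{-p'-b-1}$. By Lemma \ref{lem:window}, $g$ is $(2^b,2^{-2E})$-separated.

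We check that Definition \ref{def:V} holds with $A=8B$. For (b) this is immediate. For (a), we have shown that $\one_{\{k\}}$ is $(N,N^{-4B\tau_k})$-separated for all $N\in\mathcal D$, and each interval $[r,(2r)^2]$ meets $\mathcal D$. For (c), given $b\geq 1$, we use the items with $b\le2^j<2b$.

Finally, the admissible $V^{(0)}$ are dense in $\ell^\infty$, and those with finite support are dense in $h^m$. Letting $B\to\infty$ proves the last assertion.
\end{proof}

\begin{remark}
The windows fill a proportion $O(1/B)$ of each interval $(E,2E]$. Step 4 remains valid if arbitrary digits, for instance random ones, are inserted in the other positions beyond $B$.
\end{remark}

About the exponents $\tau_k$, Steps 2 and 4 only used that $\tau_k\geq 1$ and $\sum1/\tau_k<\infty$. This summability condition, which is similar to Kraft's inequality in coding theory, is also necessary. The next statement is not needed in the sequel.

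\begin{proposition}\label{prop:kraft}
Let $\omega$ be any real sequence. Assume that, for each $k$, there is $\alpha_k>0$ such that $\one_{\{k\}}$ is $(r,r^{-\alpha_k})$-separated for all large $r$. Then $\sum1/\alpha_k<\infty$.
\end{proposition}
\begin{proof}
Take distinct indices $k_0,\dots,k_n$ with $\alpha_{k_1}\le\dots\le\alpha_{k_n}$. For $\nu$ small, set $r_j=\lfloor\nu^{-1/\alpha_{k_j}}\rfloor$, so that $r_1\ge\dots\ge r_n$. Consider the numbers $\sum_{j=1}^n m_j(\omega_{k_j}-\omega_{k_0})$, with integers $0\le m_j\le r_j/n$. If two choices of $m$ first differ at the index $j$, the difference of the two numbers is a divisor with $q\le r_j$ and $\one_{\{k_j\}}(\bk,\bl)\ne0$. So these numbers are $\nu$ apart, and they lie in an interval of length $O(r_1)$. Hence $r_2\cdots r_n=O(1/\nu)$. Letting $\nu\to0$ gives $\sum_{j=2}^n1/\alpha_{k_j}\le1$ for every such choice of indices, and the claim follows.
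\end{proof}

\subsection{Effect of the resonant terms on the high norms}
\begin{proposition}\label{prop:growth}
In the setting of Corollary \ref{cor:cons}, assume that $\Lambda\subset\Z^d$, that $\omega_k=|k|^2+V_k$ with $V\in\ell^\infty$, and that $P$ has zero momentum. Let $s\ge1/2$ and $0<\eta\le1/2$. If $T\le e^r$ and $\|v(t)\|_{\ell^1_\eta}\le1$ on $[0,T]$, then
$$
\|v(t)\|_{H^s}\lesssim(1+t)^{s/\eta}\|v(0)\|_{H^s}\quad\text{on }[0,T].
$$
\end{proposition}
\begin{proof}
Let $g_k=\langle k\rangle^{2s}$. Consider a monomial of $L$, and let $\mu_1\ge\mu_2\ge\mu_3$ be the three largest of the $2q$ numbers $\langle\bk_j\rangle,\langle\bl_j\rangle$. We claim that
\begin{equation}\label{eq:claim}
|g(\bk,\bl)|\lesssim q^2\mu_1^{2s-1}\mu_3.
\end{equation}
Suppose first that the two largest indices are on the same side, say in $\bk$. Then $|\Omega|\le1$ yields $\mu_1^2\le q\mu_3^2+1+2q\|V\|_{\ell^\infty}\lesssim q\mu_3^2$, and \eqref{eq:claim} follows from $|g(\bk,\bl)|\le q\mu_1^{2s}$. Otherwise we may assume that they are $\bk_1$ and $\bl_1$. The zero momentum condition gives $|\bk_1-\bl_1|\le2q\mu_3$, hence $|g_{\bk_1}-g_{\bl_1}|\le4sq\,\mu_1^{2s-1}\mu_3$. The other terms contribute at most $q\mu_3^{2s}$. This proves the claim.

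The zero momentum condition also gives $\mu_1\le2q\mu_2$. Therefore
$$
|g(\bk,\bl)|\lesssim q^{s+2}\mu_1^s\mu_2^{s-\eta}\mu_3^\eta.
$$
We use \eqref{eq:diag}, sum over the positions of the three largest indices, and apply Young's inequality:
$$
|\{L^{(q)},J_g\}(v)|\lesssim q^{s+5}\|L^{(q)}\|\,\|v\|_{H^s}\|v\|_{H^{s-\eta}}\|v\|_{\ell^1_\eta}\|v\|_{\ell^1}^{2q-3}.
$$
Since $\|v\|_{\ell^1}^2\le\rho/2$ and $\|L\|_\rho\lesssim\rho^2$, the sum over $q$ is $O(\|v\|_{H^s}\|v\|_{H^{s-\eta}})$. By \eqref{eq:vfs}, $|\{R,J_g\}(v)|\lesssim e^{-r}\|v\|_{H^s}^2$. By interpolation and conservation of the mass,
$$
\|v\|_{H^{s-\eta}}\le\|v\|_{H^s}^{1-\eta/s}\|v(0)\|_{H^s}^{\eta/s}.
$$
If $v(0)\ne0$, the function $y=(\|v\|_{H^s}/\|v(0)\|_{H^s})^{\eta/s}$ thus satisfies $y'\lesssim1+e^{-r}y$ and $y(0)=1$. Hence $y\lesssim1+t$ for $t\le e^r$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
The density of $\mathcal V$ is given by Proposition \ref{prop:dense}. We fix $V\in\mathcal V$ and the constant $A$ of Definition \ref{def:V}. We only treat positive times, the negative ones being similar.

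\subsubsection{Reduction to finitely many modes}\label{sec:gal}
Let $F(y)=\sum_{q\ge2}F_qy^q$ be the primitive of $f$ which vanishes at $0$. The Galerkin truncation of \eqref{NLS} to $\Lambda=\{|k|\le K\}$ is the Hamiltonian system of
$$
H=Z_2+P,\qquad P(u)=(2\pi)^{-d}\int_{\T^d}F(|u|^2)\,\mathrm dx.
$$
Here $P$ has zero momentum and $\|P^{(q)}\|\le|F_q|$. So Section \ref{sec:NF} applies with $\rho_*$ and $M$ independent of $K$. As initial datum we take the projection of $u^{(0)}$, whose norm is at most $\eps$.

Suppose that, on a fixed interval $[0,T]$, the truncated solutions remain small in $\ell^1$ and are bounded in some $H^{s'}$, $s'>d/2$, uniformly in $K$. Their time derivatives are then bounded in $H^{s'-2}$. By Ascoli's theorem, a subsequence converges in $C^0([0,T];H^{s''})$ for all $s''<s'$. Near the functions which are small in $\ell^1$, the nonlinearity is locally Lipschitz on $H^{s''}$ for $s''>d/2$, and it is bounded on the bounded sets of $H^{s'}$. So the limit satisfies Duhamel's formula, belongs to $C^0([0,T];H^{s'})$, and is the unique solution of \eqref{NLS}.

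It is therefore enough to prove \eqref{eq:norm} and \eqref{eq:act} for the truncated systems, together with a bound in $H^{2s}$, uniformly in $K$.

\subsubsection{The bootstrap and the parameters}
Let $\kappa$ be such that $\|\cdot\|_{H^s}\le\kappa\|\cdot\|_{\beta,\sigma}$. We set
$$
\theta=2^sA,\qquad a=\frac{\sigma}{8\theta+16}.
$$
Let $T\le T_\eps$ be such that $\|u(t)\|_{H^s}\le(\kappa+1)\eps$ on $[0,T]$. We are going to prove \eqref{eq:norm} on $[0,T]$. This strictly improves the assumed bound, so by continuity both estimates hold up to $T_\eps$.

Let $N$ be the largest element of $\mathcal D$ such that $N^{\theta+2}\le\eps^{-1/2}$. The next element of $\mathcal D$ is $N^2$, so for small $\eps$
\begin{equation}\label{eq:N}
N\ge\eps^{-1/(4\theta+8)}\qquad\text{and}\qquad T_\eps\le\exp(N^{\sigma/2})\le e^{N/2}.
\end{equation}
We apply Theorem \ref{th:BNF} with $r=N$ and $\nu=N^{-\theta}$. Then $\nu^{-1}\le\eps^{-1/2}$ and $\rho\ge c_0\eps^{1/2}$. As $\|u\|_{\ell^1}\lesssim\|u\|_{H^s}\lesssim\eps$, the function $v=\Psi(u)$ is well defined on $[0,T]$, and
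\begin{equation}\label{eq:uv}
\|v(t)-u(t)\|_{H^s}\lesssim\eps^{5/2},\qquad\|v(0)\|_{\beta,\sigma}\le2\eps.
\end{equation}
We write $v=v^\le+v^>$, according to whether $|k|\le N$ or $|k|>N$. By Definition \ref{def:V}(b), both $\one_{|k|\le N}$ and $\langle k\rangle^{2s}\one_{|k|\le N}$ are $(r,\nu)$-separated.

\subsubsection{The high modes}
Corollary \ref{cor:cons}, applied to $\one_{|k|\le N}$, and the conservation of the mass give
$$
\|v^>(t)\|_{L^2}^2\lesssim\|v^>(0)\|_{L^2}^2+te^{-N}\eps^4
\lesssim\eps^2e^{-2\beta N^\sigma}+\eps^4e^{-N/2}\lesssim\eps^2e^{-2\beta'N^\sigma},
$$
where $\beta'=\min(\beta,1/4)$. Since $s>d$ is an integer, $\|v\|_{\ell^1_{1/2}}\lesssim\|v\|_{H^s}\lesssim\eps$. So Proposition \ref{prop:growth} applies in $H^{2s}$ with $\eta=1/2$:
$$
\|v(t)\|_{H^{2s}}\lesssim\eps(1+t)^{4s}\lesssim\eps\exp(4sN^{\sigma/2}).
$$
By \eqref{eq:PsiHs}, $u$ satisfies the same bound. This is the $H^{2s}$ bound required in \S\ref{sec:gal}. By the Cauchy--Schwarz inequality and \eqref{eq:N},
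$$
\|v^>(t)\|_{H^s}^2\le\|v^>(t)\|_{L^2}\|v(t)\|_{H^{2s}}\lesssim\eps^2\exp(-\beta'N^\sigma+4sN^{\sigma/2})\lesssim\eps^4.
$$

\subsubsection{The low modes and the actions}
Corollary \ref{cor:cons}, applied to $\langle k\rangle^{2s}\one_{|k|\le N}$, gives
$$
\big|\,\|v^\le(t)\|_{H^s}^2-\|v^\le(0)\|_{H^s}^2\big|\lesssim N^{2s}e^{-N/2}\eps^4\lesssim\eps^4.
$$
Thus $\|v\|_{H^s}^2$ varies by $O(\eps^4)$ on $[0,T]$. By \eqref{eq:uv}, $\|u\|_{H^s}^2$ varies by $O(\eps^{7/2})$. This proves \eqref{eq:norm} for small $\eps$ and closes the bootstrap.

We now know that $\|u(t)\|_{\ell^1}\lesssim\eps$ up to the time $T_\eps$. Definition \ref{def:V}(a) and Proposition \ref{prop:act} with $\alpha=A\tau_k$ give \eqref{eq:act}, with $c=\min(a,1/(12A))$. \qed

\subsection{Proof of Theorem \ref{th:sob}}
Let $V\in\mathcal V'$. By \S\ref{sec:gal}, we may again work with the truncated systems. The mass of the high modes is now only polynomially small at $t=0$, so we use a whole family of cutoffs.

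\subsubsection{The parameters}
We fix $\eta\in(0,1/4]$ with $s_0-\eta>d/2$, and integers $n,b_0\geq 1$ with $2^{1/n}s_0<s$ and $2^{b_0}\ge2s$. We write $N_i=N_{n,i}$, so that $N_0=2$ and $N_{i+1}=N_i^{2^{1/n}}$. Let $\theta=2^nA$, and let $b$ be the largest integer such that $2^{(\theta+2)b^2}\le\eps^{-1/2}$. For small $\eps$ we have $b>b_0$, and we set
$$
r=2^b,\qquad\nu=2^{-\theta b^2},\qquad I=n(b-b_0),\qquad T_*=N_I^{\eta(s-s_0)/s}.
$$
Then $\nu/r^2\ge\eps^{1/2}$. By Definition \ref{def:V}(c), $\one_{|k|\le N_i}$ is $(r,\nu)$-separated for all $i\le I$. Since $N_I=2^{2^{b-b_0}}$, we have $N_I^{2s}\le2^r$ and $T_*\le2^{r/4}$. As $2^{5/4}<e$,
\begin{equation}\label{eq:Tstar}
N_I^{2s}\,T_*\,e^{-r}\le1.
\end{equation}
Moreover $\log\log T_*=b\log2+O(1)\gtrsim\sqrt{|\log\eps|}$. So it is enough to reach the time $T_*$.

\subsubsection{The bootstrap}
Let $G>1$ be a constant to be chosen, and assume that $\|u(t)\|_{H^{s_0}}\le G\eps$ on $[0,T]$, with $T\le T_*$. Below, $\eps$ is small in terms of $G$, and the implicit constants do not depend on $G$. The function $v=\Psi(u)$ is well defined. By \eqref{eq:PsiHs}, the norms of $u$ and $v$ agree within a factor $2$, in $H^{s_0}$ and in $H^s$. In particular $\|v\|_{\ell^1_\eta}\le1$.

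Let $\mathcal M_i(t)=\sum_{|k|>N_i}|v_k(t)|^2$. Corollary \ref{cor:cons} and \eqref{eq:Tstar} give, for $i\le I$,
$$
\mathcal M_i(t)\lesssim\eps^2N_i^{-2s}+G^4\eps^4T_*e^{-r}\lesssim\eps^2N_i^{-2s}.
$$
Proposition \ref{prop:growth} gives $\|v(t)\|_{H^s}\lesssim\eps T_*^{s/\eta}=\eps N_I^{s-s_0}$, which is also the bound required in \S\ref{sec:gal}. Consequently
\begin{align*}
\|v(t)\|_{H^{s_0}}^2&\lesssim\|v(t)\|_{L^2}^2+\sum_{i<I}N_{i+1}^{2s_0}\mathcal M_i(t)+N_I^{-2(s-s_0)}\|v(t)\|_{H^s}^2\\
&\lesssim\eps^2\Big(1+\sum_{i\ge0}N_i^{-2(s-2^{1/n}s_0)}\Big)\lesssim\eps^2.
\end{align*}
Hence $\|u(t)\|_{H^{s_0}}\le C\eps$ on $[0,T]$, where $C\geq 1$ does not depend on $G$. The choice $G=2C$ closes the bootstrap. \qed

\subsection{Proof of Theorem \ref{th:mult}}\label{sec:mult}
\subsubsection{Choice of the potential}
We use the following result of P\"oschel--Trubowitz \cite[Chapters 2, 3 and 6]{PT87}. The Dirichlet eigenvalues of $-\partial_x^2+W$ have the form $\lambda_j=j^2+[W]+\tilde\lambda_j$, where $[W]$ is the mean value of $W$ and $\tilde\lambda\in\ell^2$. Together with the norming constants, $([W],\tilde\lambda)$ is a global real analytic system of coordinates on $L^2((0,\pi);\R)$. In particular, the map $W\mapsto([W],\tilde\lambda)$ is open from $L^2((0,\pi);\R)$ to $\R\times\ell^2$.

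By Proposition \ref{prop:dense} with $d=1$, the restrictions to $j\ge1$ of the elements of $\mathcal V\cap h^0$ are dense in $\ell^2$. So $\tilde\lambda$ is such a restriction for a dense set of $W$, and we fix $W$ in this set. The constant $[W]$ cancels in the divisors. Hence, for the frequencies $\omega_j=\lambda_j$, each $\one_{\{j\}}$ is $(r,(2r)^{-A\tau_j})$-separated for all $r\geq 1$.

\subsubsection{The Hamiltonian}
We truncate the equation to $\Lambda=\{1,\dots,K\}$ in the basis $(e_j)$. Its Hamiltonian is $H=Z_2+P$, with
$$
P_{\bk,\bl}=F_q\int_0^\pi e_{\bk_1}\cdots e_{\bk_q}e_{\bl_1}\cdots e_{\bl_q}\,\mathrm dx.
$$
Let $c_{j,n}=\int_0^\pi e_j\sin(nx)\,\mathrm dx$. These numbers are bounded, and so are the numbers
$$
(\lambda_j-n^2)c_{j,n}=\int_0^\pi We_j\sin(nx)\,\mathrm dx.
$$
Since $\lambda_j=j^2+O(1)$, we get $|c_{j,n}|\lesssim(1+|j-n|)^{-2}$. Let $\mathcal A$ be the algebra of the $2\pi$-periodic functions with summable Fourier coefficients. The bound on $c_{j,n}$ shows that the odd periodic extensions of the $e_j$ are bounded in $\mathcal A$, and that
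$$
\sum_j\Big|\int_0^\pi\phi\,e_j\,\mathrm dx\Big|\lesssim\|\phi\|_{\mathcal A}\quad\text{for every odd }\phi\in\mathcal A.
$$
We apply this to a product of $2q-1$ eigenfunctions, which is odd, and we get $\|P^{(q)}\|\le C^q|F_q|$. Thus Section \ref{sec:NF} applies, uniformly in $K$.

\subsubsection{Conclusion}
For $\gamma$ large enough,
$$
Z_2(u)+\gamma\|u\|_{L^2}^2\simeq\|u\|_{H^1}^2\simeq\sum_jj^2|u_j|^2\gtrsim\|u\|_{\ell^1}^2.
$$
Moreover $|P(u)|\lesssim\|u\|_{\ell^1}^4$ near the origin. The conservation of $H$ and of the mass therefore gives $\|u(t)\|_{\ell^1}\lesssim\|u(t)\|_{H^1}\lesssim\eps$ for all times. Proposition \ref{prop:act} with $\alpha=A\tau_j$ yields the announced estimate for the truncated systems. We let $K\to\infty$ as in \S\ref{sec:gal}, using that $H^1_0(0,\pi)$ is an algebra which embeds compactly in $C^0([0,\pi])$. \qed

\end{document}
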